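\documentclass[10pt,a4paper]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\p}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Gradient Gibbs Measures without a Gaussian Free Field Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nearest neighbour gradient models on $\Z^2$ with non-convex potentials. It is
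conjectured that every ergodic gradient Gibbs measure of such a model scales to a, possibly
anisotropic, Gaussian free field. Buchholz, Cotar, and Schweiger proved this at zero tilt for
even potentials with bounded second derivative and $V'(s)\geq\alpha s$ for $s\geq0$. We show that
the conjecture is false at non-zero tilt. We give an explicit real analytic potential in their
class and a tilt at which ergodic Gibbs measures exist and have logarithmic fluctuations, but none
of them converges to a free field, even along a subsequence. A second example shows that the
discrepancy can be arbitrarily large. The cause is an integer valued height function, encoded in
the wells of the potential, which acts as a second massless field.
\end{abstract}
{\small{\bf keywords:} Gradient Gibbs measure, non-convex potential, scaling limit,
universality, discrete Gaussian model}

\section{Introduction}
A gradient model is a random function $\p:\Z^d\to\R$ with formal distribution
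\begin{align}\label{eq:formal}
 \exp\Big(-\sum_{x}\sum_{i=1}^d V\big(\p(x+e_i)-\p(x)\big)\Big)\prod_x\dd\p(x).
\end{align}
Such models describe interfaces and, when $\p$ is vector valued, elastic solids. The field is
massless, and the basic question is what it looks like on large scales. The expected answer is that
for every ergodic Gibbs measure there is a positive definite matrix $q$ such that the rescaled field
converges to the Gaussian free field with covariance $(-\nabla\cdot q\nabla)^{-1}$. The potential and
the tilt would then influence the limit only through $q$.

For uniformly convex $V$ this was proved by Naddaf and Spencer \cite{NS} and by Giacomin, Olla, and
Spohn \cite{GOS}. Armstrong and Wu \cite{AW} identified $q$ as the Hessian of the surface tension.
Cotar and Deuschel \cite{CD} reduced certain non-convex models at high temperature to the convex case.
The renormalisation group approach begun by Brydges and Yau \cite{BY} reaches low temperatures and small
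tilts \cite{AKM,ABKM}. There $q$ is a parameter of the Gaussian reference measure which has to be tuned.
The finite range decomposition of Buchholz \cite{Buc} was designed to make the renormalisation map
smooth in this parameter.

Outside the perturbative regimes, Biskup and Koteck\'y \cite{BK} showed that a non-convex model can have
several ergodic measures with zero tilt. Biskup and Spohn \cite{BS} proved that each of them still scales
to a free field if $e^{-V}$ is a mixture of centred Gaussians with uniformly elliptic variances.
Buchholz, Cotar, and Schweiger \cite{BCS} recently extended this to all even $V$ with bounded $V''$ and
$V'(s)\geq\alpha s$ for $s\geq0$. Both results require zero tilt. The introduction of \cite{BCS} records
the conjecture that the limit is always a free field, and singles out non-zero tilt as a hard open problem.

We answer this question in the negative. For an explicit potential which satisfies all hypotheses of
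\cite{BCS}, and a suitable tilt, no matrix $q$ describes the large scale behaviour of any ergodic Gibbs
measure. No parameter of the potential is tuned to a critical value, and the variances are comparable to
those of the free field on all scales. What fails is the dependence of the covariance on the direction of
the wave vector. Other limits are known for different kinds of height functions, such as that of the
stochastic six-vertex model \cite{Agg}. We are not aware of an earlier example of the form
\eqref{eq:formal} with a finite potential of quadratic growth.

The mechanism is the one known in physics as the phason of an incommensurate crystal. Our potentials have
a long sequence of wells, and the label of the well occupied by $\nabla\p$ is, up to bound defects, the
gradient of an integer valued height function. This function is rough and couples anisotropically to $\p$.
The coexistence of roughness with bound defects resembles the intermediate phase of clock models found by
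Fr\"ohlich and Spencer \cite{FS}. Their delocalisation theorem is our only multi-scale input. We combine it
with an inequality of Regev and Stephens-Davidowitz \cite{RSD} for Gaussians on lattices, whose usefulness
for height functions was shown by Aizenman, Harel, Peled, and Shapiro \cite{AHPS}. Delocalisation under
arbitrary shifts was studied by Garban and Sep\'ulveda \cite{GS}. Upper bounds from Fourier positivity go
back at least to Fr\"ohlich and Park \cite{FP}; see also \cite{EL}.

Section \ref{sec:setting} contains the definitions, the two theorems, and a heuristic computation.
Section \ref{sec:lower} gives lower bounds on the variance of integer valued fields. In Section
\ref{sec:upper} duality turns them into upper bounds for gradient Gibbs measures. The theorems are proved in
Section \ref{sec:proofs}, and two elementary lemmas are deferred to the appendix.

Notation: We identify a quadratic form $Q$ with its symmetric operator, so that $Q(h)=\la h,Qh\ra$.
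Scalar products and norms on discrete sets refer to the counting measure. A function is called positive
definite if it is the Fourier transform of a finite positive measure.

\section{Setting and Main Results}\label{sec:setting}
The edges of $\Z^2$ are the pairs $e=(x,i)$ with $i\in\{1,2\}$. They are horizontal for $i=1$ and vertical
for $i=2$. We write $\nabla\p(e)=\nabla_i\p(x)=\p(x+e_i)-\p(x)$. For a finitely supported function $j$ on
the edges set
\begin{align}
 \|j\|_*^2=\sup_w\big(2\la j,\nabla w\ra-\|\nabla w\|^2\big)\leq\|j\|^2,
\end{align}
where $w:\Z^2\to\R$ is finitely supported. This is the variance of $\la j,\nabla\p\ra$ for the discrete
free field.

It is convenient to allow one potential for each direction. A law $\mu$ on functions $\p:\Z^2\to\R$ modulo
constants is a gradient Gibbs measure for $(V_1,V_2)$ if the following holds for every finite set $B$.
Given $\p$ outside $B$, its values in $B$ have a density proportional to
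$\exp(-\sum V_i(\nabla_i\p(x)))$, where the sum runs over the edges meeting $B$. We denote by $\G(u)$ the
set of shift invariant ergodic gradient Gibbs measures with $\E_\mu|\nabla\p(0)|^2<\infty$ and tilt
$\E_\mu\nabla\p(0)=u\in\R^2$. In both theorems $V_1=V_2=V$.

For $f\in C_c^\infty(\R^2,\R^2)$ and a positive definite matrix $q$ let
\begin{align}
 F_R(f)=\frac1R\sum_{x\in\Z^2}f(x/R)\cdot(\nabla\p(x)-u),\qquad
 \mathfrak Q_q(f)=\int_{\R^2}\frac{|k\cdot\hat f(k)|^2}{k\cdot qk}\,\frac{\dd k}{(2\pi)^2}.
\end{align}
We say that $\mu\in\G(u)$ \emph{has a free field limit point} if there are $q$ and $R_n\to\infty$ such
that, for every $f$, the law of $F_{R_n}(f)$ converges to the centred normal law with variance
$\mathfrak Q_q(f)$. Our main result reads as follows.

\begin{theorem}\label{th:main}
There is $a_0>0$ with the following property. Let $0<a\leq a_0$, $\lambda\geq\lambda_0(a)$,
$0<\eps\leq\eps_0(a)$, and let $\ell\geq\ell_0(a,\lambda,\eps)$ be an even integer. Set $u=(\ell/2,0)$ and
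\begin{align}\label{eq:V}
 V(s)=\frac a2s^2-\lambda\sin^2\Big(\frac{\pi s}{\ell}\Big)\cos(2\pi s)
 -\log\Big(1+\frac{\eps}{2-\cos(2\pi s)}\Big).
\end{align}
\begin{enumerate}
\item $V$ is even and real analytic, $V''$ is bounded, and $V'(s)\geq as/2$ for $s\geq0$.
\item $\G(u)$ is not empty. There are $c,C>0$ such that for all $\mu\in\G(u)$ and all finitely supported $j$
\begin{align}
 c\|j\|_*^2\leq\Var_\mu\la j,\nabla\p\ra\leq C\|j\|_*^2 .
\end{align}
\item No $\mu\in\G(u)$ has a free field limit point.
\end{enumerate}
\end{theorem}

To measure the failure we test the field against wave packets. Fix a non-zero $\chi\in C_c^\infty(\R^2)$.
For $k\in\R^2\setminus\{0\}$ let $v_{k,T}$ be the multiple of $\chi(x/T)\cos(k\cdot x)$ with
$\int|\nabla v_{k,T}|^2=1$. As $T\to\infty$ the Fourier transform of $v_{k,T}$ concentrates at $\pm k$, so that
\begin{align}\label{eq:packet}
 \int\partial_iv_{k,T}\,\partial_{i'}v_{k,T}\to\frac{k_ik_{i'}}{|k|^2},\qquad
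 \mathfrak Q_q(\nabla v_{k,T})\to\frac{|k|^2}{k\cdot qk}.
\end{align}
Define
\begin{align}
 \sigma_+(k)=\limsup_{T\to\infty}\limsup_{R\to\infty}\E_\mu F_R(\nabla v_{k,T})^2,
\end{align}
and define $\sigma_-(k)$ in the same way with lower limits. For a free field both equal
$\sigma(k)=|k|^2/(k\cdot qk)$, and therefore
\begin{align}\label{eq:trace}
 \frac1{\sigma(e_1)}+\frac1{\sigma(e_2)}=\frac1{\sigma(1,1)}+\frac1{\sigma(1,-1)}.
\end{align}
The second theorem shows that this identity can fail by any factor.

\begin{theorem}\label{th:large}
For every $M>1$ there are an even real analytic potential $V$, a tilt $u$ with $\G(u)\neq\emptyset$, and
$\sigma_0>0$ such that every $\mu\in\G(u)$ satisfies
\begin{align}
 \sigma_-(e_1),\ \sigma_-(e_2)\geq\sigma_0,\qquad\sigma_+(1,1),\ \sigma_+(1,-1)\leq\sigma_0/M .
\end{align}
No such $\mu$ has a free field limit point. The potential is the sum of $as^2/2$, for some $a>0$, and a
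periodic function.
\end{theorem}

\begin{remark}\label{rem:main}
\begin{enumerate}
\item By \cite{BCS}, every measure in $\G(0)$ for the potential \eqref{eq:V} does scale to a free field.
Thus the restriction to zero tilt in that result cannot be removed.
\item If the potential may depend on the direction, there is a simpler example at zero tilt. The proof of
Theorem \ref{th:main} shows that parts 2 and 3 hold with $u=0$ for
\begin{align}\label{eq:dipole}
 V_1(s)=\frac a2s^2-\lambda\cos(2\pi s),\qquad V_2(s)=\frac a2s^2,
\end{align}
where $a\leq a_0$ and $\lambda\geq\lambda_0(a)$. This is the sine-Gordon representation of a lattice gas of
dipoles parallel to one axis.
\item The proofs use that $d=2$ and that $V$, up to a linear term, is symmetric about both components of the
tilt. We expect the conclusion to persist for nearby tilts and the limits to be Gaussian, but we prove
neither. The Gaussian mixtures of \cite{BS} are not covered.
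\end{enumerate}
\end{remark}

We give a heuristic explanation, which is not used in the proofs. Suppose that $V_i(s)$ is $as^2/2$ plus a
periodic function with wells at $\Z/\omega_i$, and let $n(e)$ be the label of the well occupied by
$\nabla\p(e)$. If the wells are narrow, the vortices of $n$ form bound pairs, and on large scales
$n=\nabla h$ with $h$ integer valued. The energy is then roughly
\begin{align}
 \frac a2\|\nabla\p\|^2+\frac\beta2\sum_i\|\omega_i\nabla_i\p-\nabla_ih\|^2 .
\end{align}
If $a$ and $\beta(\omega_1-\omega_2)^2$ are small, $h$ is rough and can be treated as a real field.
Integrating it out leaves for $\p$ the inverse covariance
\begin{align}
 a|k|^2+\beta(\omega_1-\omega_2)^2\,\frac{k_1^2k_2^2}{|k|^2}.
\end{align}
This is homogeneous of degree two, but it is not a quadratic form. The purpose of the tilt is to let
horizontal and vertical edges see different parts of one potential $V$. In Theorem \ref{th:large} they see
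wells with different spacings. In Theorem \ref{th:main} only the horizontal edges see wells.

\section{Lower Bounds for Integer Valued Fields}\label{sec:lower}
Let $\Gamma$ be a lattice in a Euclidean space and $Q$ a non-negative quadratic form. We call a positive
function $p$ on $\Gamma$ a \emph{$Q$-mixture} if, for some positive measure $\varpi$,
\begin{align}
 p(h)=e^{-Q(h)/2}\int e^{\la t,h\ra}\,\varpi(\dd t).
\end{align}
We use the same term for a probability measure with such weights. For $\Gamma=\Z$ and $Q(n)=\kappa n^2$ we
speak of a $\kappa$-mixture. The following rules will be used without comment.
\begin{itemize}
\item The product of a $Q$-mixture and a $Q'$-mixture is a $(Q+Q')$-mixture.
\item If $p$ is a $Q$-mixture and $A$ is a homomorphism into $\Gamma$, then $h\mapsto p(h_0+Ah)$ is a
$Q\circ A$-mixture.
\item A $Q$-mixture is a $Q'$-mixture for every $Q'\geq Q$, because $e^{(Q'-Q)/2}$ is the Laplace transform
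of a Gaussian measure.
\end{itemize}

We rely on two known results.

\begin{theorem}[{\cite[Theorem 2.1]{RSD}}]\label{th:RSD}
Let $Q$ be positive definite and $Z(x)=\sum_{h\in\Gamma}e^{-Q(h+x)/2}$. Then for all $x,y$
\begin{align}
 Z(x)^2Z(y)^2\leq Z(0)^2\,Z(x+y)\,Z(x-y).
\end{align}
\end{theorem}

For a square $\Lambda\subset\Z^2$ with an even number of sites on each side, let $\Gamma_\Lambda$ be either
the lattice of integer valued functions on $\Lambda$ modulo constants (free boundary condition), or the
lattice of those which vanish on the boundary (zero boundary condition). Let $\nabla^*\nabla$ be the
corresponding Laplacian.

\begin{theorem}[Fr\"ohlich and Spencer \cite{FS}]\label{th:FS}
For every $\eps>0$ there is $\kappa(\eps)>0$ such that the following holds for $0<\kappa\leq\kappa(\eps)$,
all $\Lambda$, and both boundary conditions. If $h\in\Gamma_\Lambda$ has law proportional to
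$e^{-\kappa\|\nabla h\|^2/2}$, then
\begin{align}
 \E\, e^{\la f,h\ra}\geq\exp\Big(\frac{\la f,(\nabla^*\nabla)^{-1}f\ra}{2(1+\eps)\kappa}\Big)
\end{align}
for all $f$, where $\sum f=0$ is required in the free case.
\end{theorem}
Detailed proofs are given in \cite{KP} for the free and in \cite{Wir} for the zero boundary condition.
Expanding at $f=0$ shows that the covariance of $h$ is at least $((1+\eps)\kappa\nabla^*\nabla)^{-1}$.
From now on $\kappa_0=\kappa(1)$.

\begin{lemma}\label{le:compare}
Let the law of $m\in\Gamma$ be a $Q$-mixture. Let $A:\Gamma_0\to\Gamma$ be a homomorphism of lattices, and let
$Q_0\geq Q\circ A$ be positive definite. If $h\in\Gamma_0$ has law proportional to $e^{-Q_0/2}$, then for all $f$
\begin{align}
 \Var\la f,m\ra\geq\Var\la f,Ah\ra .
\end{align}
\end{lemma}
\begin{proof}
Assume first that $A$ is the identity. The law of $m$ is a $Q_0$-mixture. Conditioning decreases the
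variance on average, so we may assume that this law is proportional to $e^{-Q_0(m+x)/2}$ for some $x$.
Let $C_x$ be its covariance, and define $Z$ with the form $Q_0$. The Hessian of $\log Z$ at $x$ is
$Q_0C_xQ_0-Q_0$. Taking logarithms in Theorem \ref{th:RSD} and letting $y\to0$ shows that this Hessian is
smallest at $x=0$. Hence $C_x\geq C_0$.

In general we condition on the coset $m_0+A\Gamma_0$ which contains $m$. Choose a complement
$\Gamma_0=\ker A\oplus\Gamma_1$ and write $m=m_0+Ah_1$ with $h_1\in\Gamma_1$. Let $h_0\in\ker A$ be independent
of $h_1$, with law proportional to $e^{-\delta Q_0/2}$. The law of $h_0+h_1$ is a $(1+C\delta)Q_0$-mixture,
with $C$ independent of $\delta$. Apply the first case and let $\delta\to0$.
\end{proof}

The next proposition extends Theorem \ref{th:FS} to inhomogeneous and anisotropic weights, with almost no
loss in the constant.

\begin{proposition}\label{pr:FS}
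Let $\kappa\leq\kappa(\eps)$, and let the law of $h\in\Gamma_\Lambda$ be a $Q$-mixture with
$Q\leq\kappa\|\nabla\cdot\|^2$. Then for all $j$, and all real $w$ with the same boundary condition as $h$,
\begin{align}
 \Var\la j,\nabla h\ra\geq2\la j,\nabla w\ra-Q(w)-\eps\kappa\|\nabla w\|^2 .
\end{align}
\end{proposition}
\begin{proof}
Set $Q_0=\kappa\nabla^*\nabla$, $D=Q_0-Q\geq0$, and $g=\nabla^*j$. Let $\xi$ be an independent standard
Gaussian vector and $t=D^{1/2}h+\xi$. Given $t$, the law of $h$ is a $Q_0$-mixture. By Lemma
\ref{le:compare} and Theorem \ref{th:FS},
\begin{align}
 \Var\big(\la f,h\ra\mid t\big)\geq\la f,((1+\eps)Q_0)^{-1}f\ra\geq2\la f,w\ra-(1+\eps)Q_0(w).
\end{align}
Take $f=g+Dw$. Since $\la f,h\ra-\la D^{1/2}w,t\ra=\la g,h\ra-\la D^{1/2}w,\xi\ra$, we obtain
\begin{align}
 \Var\la g,h\ra+D(w)\geq\E\Var\big(\la f,h\ra\mid t\big)\geq2\la g,w\ra+2D(w)-(1+\eps)Q_0(w).
\end{align}
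This is the claim.
\end{proof}

In particular, if $h$ has weights $\prod_ep_e(\nabla h(e))$ and every $p_e$ is a $\kappa_0$-mixture, then
\begin{align}\label{eq:FS0}
 \Var\la j,\nabla h\ra\geq2\la j,\nabla w\ra-2\kappa_0\|\nabla w\|^2 .
\end{align}
This hypothesis holds for all sufficiently flat weights, without any symmetry or convexity.

\begin{lemma}\label{le:mixture}
For every $\kappa>0$ there is $\delta(\kappa)>0$ such that $e^{-W}$ is a $\kappa$-mixture whenever
$W:\Z\to\R$ satisfies $|W(n+1)-2W(n)+W(n-1)|\leq\delta(\kappa)$ for all $n$.
\end{lemma}
\begin{proof}
Let $\delta$ bound the second differences, and let $L_m$ be the affine function which agrees with $W$ at $m$
and $m+1$. Then $|W(n)-L_m(n)|\leq\delta(n-m)^2$. Consider the kernels
\begin{align}
 T_0(n,m)=e^{-\kappa(n-m)^2/2},\qquad T(n,m)=e^{W(n)-L_m(n)}\,T_0(n,m)
\end{align}
as operators on $\ell^\infty(\Z)$. The symbol of $T_0$ is smooth, and it is strictly positive by Poisson
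summation. So $T_0$ is invertible, and $T_0^{-1}1$ is a positive constant. Moreover
\begin{align}
 \|T-T_0\|\leq\sum_ne^{-\kappa n^2/2}(e^{\delta n^2}-1)\to0\qquad\text{as }\delta\to0 .
\end{align}
For small $\delta$ the sequence $x=T^{-1}1$ therefore exists and is positive. The equation $Tx=1$ reads
$e^{-W(n)}=\sum_mx_me^{-L_m(n)-\kappa(n-m)^2/2}$.
\end{proof}

\section{Upper Bounds by Duality}\label{sec:upper}
Throughout this section we make the following assumption.

\medskip\noindent{\bf (H)} For $i=1,2$ the function $V_i(s)-as^2/2$ is smooth, even, and periodic. For some
$b\in[a/2,a]$,
\begin{align}\label{eq:H}
 e^{-V_i(s)}=e^{-bs^2/2}\,\vartheta_i(s)\,\rho_i(s),\qquad
 \vartheta_i(s)=\sum_{m\in\Z}c_i(m)\,e^{2\pi\ii\omega_ims},
\end{align}
where $\rho_i$ is positive definite, $\omega_i>0$, and $c_i\geq0$ is even and summable.
\medskip

Let $\Lambda=\{0,\ldots,n_1\}\times\{0,\ldots,n_2\}$, and let $E$ be the set of edges with an endpoint in the
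interior of $\Lambda$. Let $P$ be the orthogonal projection in $\R^E$ onto the gradients of functions which
vanish on $\partial\Lambda$. Note that $\|Pj\|\leq\|j\|_*$. For $b'>0$ we denote by $\Nc_\Lambda(b')$ the set
of probability measures on such functions with a density proportional to
\begin{align}
 e^{-b'\|\nabla\p\|^2/2}\prod_{(x,i)\in E}\vartheta_i(\nabla_i\p(x))
 \int_{\R^E}e^{\ii\la r,\nabla\p\ra}\,\varsigma(\dd r),
\end{align}
where $\varsigma$ is any finite positive measure. The Gibbs measure $\nu_0$ with zero boundary values belongs
to $\Nc_\Lambda(b)$.

To $\nu\in\Nc_\Lambda(b')$ we associate the dual probability measure on pairs $(m,r)\in\Z^E\times\R^E$
proportional to
\begin{align}\label{eq:dual}
 e^{-\|PY\|^2/(2b')}\prod_{e=(x,i)\in E}c_i(m(e))\ \varsigma(\dd r),\qquad
 Y(x,i)=2\pi\omega_i\,m(x,i)+r(x,i).
\end{align}
We write $\E^*$ for its expectation. Expanding the functions $\vartheta_i$ and performing the Gaussian
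integral gives
\begin{align}\label{eq:laplace}
 \E_\nu e^{\la j,\nabla\p\ra}=e^{\|Pj\|^2/(2b')}\,\E^*e^{\ii\la Pj,Y\ra/b'}\leq e^{\|j\|_*^2/(2b')} .
\end{align}
Comparing the terms of second order in $j$ we find
\begin{align}\label{eq:variance}
 \E_\nu\la j,\nabla\p\ra^2=\frac{\|Pj\|^2}{b'}-\frac{\E^*\la Pj,Y\ra^2}{b'^2}.
\end{align}
Thus lower bounds for the dual variance are upper bounds for the variance of $\p$.

The dual measure contains a height function. Label the unit squares in $\Lambda$ by their lower left corners,
which form the set $\Lambda^*=\{0,\ldots,n_1-1\}\times\{0,\ldots,n_2-1\}$. For $\psi:\Lambda^*\to\R$ define
$A_1\psi,A_2\psi\in\R^E$ by
\begin{align}
 A_1\psi(x,1)=\psi(x)-\psi(x-e_2),\qquad A_2\psi(x,2)=\psi(x)-\psi(x-e_1),
\end{align}
and by $A_1\psi(x,2)=A_2\psi(x,1)=0$. Summation by parts shows that $A_1\psi-A_2\psi$ is orthogonal to all
gradients of functions which vanish on $\partial\Lambda$. Hence
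\begin{align}\label{eq:A}
 PA_1\psi=PA_2\psi,\qquad\|A_1\psi\|=\|\nabla_2\psi\|,\qquad\|A_2\psi\|=\|\nabla_1\psi\| .
\end{align}

The following version of the variational principle transfers bounds from $\Nc_\Lambda$ to \emph{every}
ergodic Gibbs measure. No uniqueness is needed.

\begin{lemma}\label{le:transfer}
Let $j$ be finitely supported, $X_x=\la j(\cdot-x),\nabla\p\ra$, and let $G(s)=s^2$ or
$G(s)=\cos s-1+s^2/2$. Fix $K\in\mathbb N$, $r_0>0$, a continuous function $B$, and a sequence of rectangles
with bounded aspect ratio whose sides tend to infinity. Suppose that
\begin{align}
 \E_\nu G(X_x)\leq B(b')
\end{align}
for all these rectangles $\Lambda$, all $b'\in(b/2,b]$, all $\nu\in\Nc_\Lambda(b')$, and all
$x\in(K\Z)^2\cap\Lambda$ at distance at least $r_0$ from $\partial\Lambda$. Then $\E_\mu G(X_0)\leq B(b)$ for
all $\mu\in\G(0)$.
\end{lemma}
\begin{proof}
Increase $r_0$ so that each $X_x$ depends only on edges in $E$. Let $I$ be the set of admissible $x$, and
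$S=\sum_{x\in I}G(X_x)$. Note that $|I|\geq c|\Lambda|$ for large $\Lambda$.

Step 1: We have $\sum_xX_x^2\leq L\|\nabla\p\|^2$ with $L=(\sum|j|)^2$. Let $t_0>0$ be small and
$0\leq t\leq t_0$. As a function of $\nabla\p\in\R^E$, the expression $\exp(tS-t_0L\|\nabla\p\|^2)$ is positive
definite. Indeed, up to a constant it is a product of a centred Gaussian factor and, for the second choice of
$G$, exponentials of cosines with non-negative coefficients. Hence the measure $\nu_t$ proportional to
$e^{tS}\nu_0$ lies in $\Nc_\Lambda(b')$ with $b'=b-2Lt_0$, and
\begin{align}\label{eq:step1}
 \log\E_{\nu_0}e^{t_0S}=\int_0^{t_0}\E_{\nu_t}S\,\dd t\leq t_0|I|B(b').
\end{align}

Step 2: Let $\p$ have law $\mu$, and let $\zeta$ be the harmonic extension to $\Lambda$ of
$\p|_{\partial\Lambda}$. We claim that
\begin{align}\label{eq:zeta}
 \E_\mu\|\nabla\zeta\|^2=o(|\Lambda|).
\end{align}
By the mean ergodic theorem $(\p(ne_i)-\p(0))/n$ converges in $L^2$. A shift changes this expression by
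$O(1/n)$ in $L^2$, so the limit is shift invariant and equals the tilt, which is zero. Consequently
$\E_\mu|\p(x)-\p(0)|^2=o(|x|^2)$. Multiply $\p-\p(0)$ by a cutoff which equals one on $\partial\Lambda$ and
decreases linearly to zero over the distance $\delta|\Lambda|^{1/2}$. The product has expected Dirichlet energy
at most $C\delta|\Lambda|+\delta^{-2}o(|\Lambda|)$. Since $\zeta$ minimises the energy and $\delta$ is
arbitrary, \eqref{eq:zeta} follows.

Step 3: Put $\p'=\p-\zeta$, so that $\|\nabla\p\|^2=\|\nabla\p'\|^2+\|\nabla\zeta\|^2$ on $E$. The functions
$V_i(s)-as^2/2$ are Lipschitz. So the conditional law of $\p'$, given $\p$ outside the interior of $\Lambda$,
has density at most $\exp(C|\Lambda|^{1/2}\|\nabla\zeta\|)$ with respect to $\nu_0$. Jensen's inequality,
\eqref{eq:step1}, and \eqref{eq:zeta} give
\begin{align}
 t_0\,\E_\mu S(\p')\leq t_0|I|B(b')+o(|\Lambda|).
\end{align}
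Finally, $|S(\p)-S(\p')|\leq C\|\nabla\zeta\|(\|\nabla\p\|+\|\nabla\zeta\|)$, and the right hand side has
expectation $o(|\Lambda|)$. Since $\E_\mu S(\p)=|I|\,\E_\mu G(X_0)$, we obtain $\E_\mu G(X_0)\leq B(b')$.
Now let $t_0\to0$.
\end{proof}

\begin{proposition}\label{pr:basic}
The set $\G(0)$ is not empty, and every $\mu\in\G(0)$ satisfies
\begin{align}\label{eq:moments}
 \E_\mu\la j,\nabla\p\ra^2\leq\frac{\|j\|_*^2}{b},\qquad
 \E_\mu\la j,\nabla\p\ra^4\leq C\,\frac{\|j\|_*^4}{b^2}.
\end{align}
If $\mu$ has a free field limit point with matrix $q$, then for all $k\neq0$
\begin{align}\label{eq:sandwich}
 \sigma_-(k)\leq\frac{|k|^2}{k\cdot qk}\leq\sigma_+(k).
\end{align}
\end{proposition}
\begin{proof}
Average the measures $\nu_0$ over translations and let $\Lambda$ grow. By \eqref{eq:variance} the gradients
are tight. Any limit is a shift invariant gradient Gibbs measure with
$\E\la j,\nabla\p\ra^2\leq\|j\|^2/b$. In particular the spatial averages of $\nabla\p$ tend to zero in $L^2$.
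Almost all ergodic components are again Gibbs measures (see \cite[Chapter 14]{Geo}), so they lie in $\G(0)$.

The first bound in \eqref{eq:moments} follows from \eqref{eq:variance} and Lemma \ref{le:transfer}. For the
second, \eqref{eq:laplace} gives $\E_\nu\la j,\nabla\p\ra^4\leq C\|j\|_*^4/b'^2$ for $\nu\in\Nc_\Lambda(b')$.
The function $G(s)=\cos s-1+s^2/2$ satisfies $0\leq G(s)\leq s^4/24$. We apply Lemma \ref{le:transfer} to
$\delta j$, divide by $\delta^4$, and let $\delta\to0$ using Fatou's lemma.

By \eqref{eq:moments} the variables $F_R(f)^2$ are uniformly integrable. Convergence in law therefore implies
convergence of the second moments, and \eqref{eq:sandwich} follows from \eqref{eq:packet}.
\end{proof}

For $v\in C_c^\infty(\R^2)$ write $v^R(x)=v(x/R)$. By \eqref{eq:moments}, the difference of $F_R(\nabla v)$ and
$\la\nabla v^R,\nabla\p\ra$ is $O(1/R)$ in $L^2(\mu)$. We may therefore compute $\sigma_\pm$ from the latter.

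The next two propositions improve on the bound $\sigma_+\leq1/b$ in directions off the axes.

\begin{proposition}\label{pr:one}
Let $\vartheta_1(s)=e^{\lambda\cos(2\pi s)}$ and $\vartheta_2=1$. If $K\geq K_0(a)$ is an integer and
$\lambda\geq\lambda_0(K)$, then every $\mu\in\G(0)$ satisfies
\begin{align}
 \sigma_+(\pm K^{-1},1)\leq\frac1b-\frac{\pi^2}{2\kappa_0Kb^2}.
\end{align}
\end{proposition}
\begin{proof}
Take $\Lambda^*=\{0,\ldots,KN\}\times\{0,\ldots,N\}$ with $N$ odd. Let $b'\geq a/4$ and
$\nu\in\Nc_\Lambda(b')$, and let $v$ be supported in the interior of $\Lambda$.

Step 1: We compare the dual measure with an anisotropic discrete Gaussian model. The variable $m$ lives on the
horizontal edges, and $c_1(m)=I_m(\lambda)$ is the modified Bessel function. Let
$\kappa=\min(K^{-2},\kappa_0/(3K))$. By Lemmas \ref{le:flat} and \ref{le:mixture}, $c_1$ is a $\kappa$-mixture
for $\lambda\geq\lambda_0(K)$. Given $r$, the law of $m$ is then a $Q$-mixture with
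$Q(m)=\kappa\|m\|^2+4\pi^2\|Pm\|^2/b'$. By \eqref{eq:A},
\begin{align}
 Q(A_1\psi)\leq\frac{16\pi^2}{a}\|\nabla_1\psi\|^2+\kappa\|\nabla_2\psi\|^2 .
\end{align}
We move the weak vertical bonds to the columns in $K\Z$. For $0\leq n'<K$, the difference
$\nabla_2\psi(Kn+n',y)$ is the sum of $\nabla_2\psi(Kn,y)$ and two horizontal increments of length $n'$.
The Cauchy-Schwarz inequality gives
\begin{align}
 \|\nabla_2\psi\|^2\leq3K\sum_{n,y}|\nabla_2\psi(Kn,y)|^2+6K^2\|\nabla_1\psi\|^2 .
\end{align}
Hence, with $C_a=16\pi^2/a+6$,
\begin{align}
 Q(A_1\psi)\leq Q_0(\psi):=C_a\|\nabla_1\psi\|^2+\kappa_0\sum_{n,y}|\nabla_2\psi(Kn,y)|^2 .
\end{align}
Let $\psi$ be integer valued modulo constants, with law proportional to $e^{-Q_0/2}$. We have
$\la\nabla v,A_1\psi\ra=\la\nabla v,A_2\psi\ra$ by \eqref{eq:A}. So Lemma \ref{le:compare} yields
\begin{align}\label{eq:one1}
 \E^*\la\nabla v,Y\ra^2\geq4\pi^2\Var\la\nabla v,A_2\psi\ra .
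\end{align}

Step 2: We integrate out the intermediate columns. The function $h(n,y)=\psi(Kn,y)$ lives on the square
$\{0,\ldots,N\}^2$. Its vertical edges carry the weight $e^{-\kappa_0n^2/2}$. Its horizontal edges carry the
$K$-fold convolution of $e^{-C_an^2/2}$, which is a $\kappa_0$-mixture for $K\geq K_0(a)$ by Lemmas
\ref{le:flat} and \ref{le:mixture}. Given $h$, the $K$ increments of $\psi$ along a horizontal edge of the
coarse square are exchangeable. Therefore
\begin{align}
 \E\big(\la\nabla v,A_2\psi\ra\mid h\big)=\la\bar v,\nabla_1h\ra,\qquad
 \bar v(n,y)=\frac1K\sum_{n'=1}^K\nabla_2v(Kn+n',y).
\end{align}
We combine \eqref{eq:variance}, \eqref{eq:one1}, and \eqref{eq:FS0} with the free boundary condition. For every
$w$ supported inside the coarse square this gives
\begin{align}\label{eq:one2}
 \E_\nu\la\nabla v,\nabla\p\ra^2\leq\frac{\|\nabla v\|^2}{b'}
 -\frac{4\pi^2}{b'^2}\big(2\la\bar v,\nabla_1w\ra-2\kappa_0\|\nabla w\|^2\big).
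\end{align}

Step 3: The right hand side is unchanged if $v$ is translated by an element of $(K\Z)^2$ and $w$ is translated
accordingly. By Lemma \ref{le:transfer}, \eqref{eq:one2} holds for $\mu$, with $b'=b$ and for all finitely
supported $v$ and $w$. Insert $v_{k,T}^R$ for $v$, and $w(n,y)=t\,v_{k,T}(Kn/R,y/R)$. Letting $R\to\infty$ and
then $T\to\infty$, we get from \eqref{eq:packet}
\begin{align}
 \sigma_+(k)\leq\frac1b-\frac{4\pi^2}{b^2|k|^2}
 \Big(2t\,k_1k_2-2\kappa_0t^2\big(Kk_1^2+K^{-1}k_2^2\big)\Big).
\end{align}
For $k=(\pm K^{-1},1)$ the maximum of the bracket over $t$ is $1/(4\kappa_0K)$, and $|k|^2\leq2$.
\end{proof}

\begin{proposition}\label{pr:two}
Let $c_1(m)=c_2(m)=e^{-\kappa_1m^2/2}$, $\omega_1=1+\Delta$, and $\omega_2=1$. Put $\gamma=\pi^2\Delta^2/b>0$, and
assume that $\kappa_1+2\gamma\leq\kappa(\eps)$. Then every $\mu\in\G(0)$ satisfies
\begin{align}
 \sigma_+(1,\pm1)\leq\frac1b\Big(\eps+\frac{\kappa_1}{\gamma}\Big).
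\end{align}
\end{proposition}
\begin{proof}
Let $\Lambda^*$ be a square with an even number of sites on each side, and let $b'\in(b/2,b]$. Write
$(\omega m)(x,i)=\omega_im(x,i)$. Given $r$, the law of $m$ under \eqref{eq:dual} is a $Q$-mixture with
\begin{align}
 Q(m)=\kappa_1\|m\|^2+4\pi^2\|P(\omega m)\|^2/b' .
\end{align}
For $m=A_1\psi-A_2\psi$, \eqref{eq:A} gives $P(\omega m)=\frac\Delta2P(A_1\psi+A_2\psi)$. Hence
\begin{align}
 Q(m)\leq\kappa'\|\nabla\psi\|^2,\qquad\kappa'=\kappa_1+\pi^2\Delta^2/b'\leq\kappa(\eps).
\end{align}
Lemma \ref{le:compare}, Theorem \ref{th:FS}, and \eqref{eq:variance} now imply
\begin{align}
 \E_\nu\la\nabla v,\nabla\p\ra^2\leq\frac{\|\nabla v\|^2}{b'}-\frac{\pi^2\Delta^2}{b'^2}
 \big(2\la\nabla v,A_1w+A_2w\ra-(1+\eps)\kappa'\|\nabla w\|^2\big)
\end{align}
for $v$ and $w$ supported inside $\Lambda$. By Lemma \ref{le:transfer} the same holds for $\mu$ with $b'=b$.
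Insert $v=v_{k,T}^R$ and $w=tv$ with $k=(1,\pm1)$. In the limit, $\la\nabla v,A_1v+A_2v\ra$ tends to
$2k_1k_2/|k|^2=\pm1$. Optimising in $t$ we find
\begin{align}
 b\,\sigma_+(1,\pm1)\leq1-\frac{\gamma}{(1+\eps)(\kappa_1+\gamma)}\leq\eps+\frac{\kappa_1}{\gamma}.
\end{align}
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}
We begin with two observations. First, a linear term in $V_i$ does not affect the Gibbs property. So
subtracting $u$ from $\nabla\p$ identifies $\G(u)$ for $V$ with $\G(0)$ for the potentials
\begin{align}\label{eq:shift}
 V_i(s)=V(s+u_i)-au_is-au_i^2/2 .
\end{align}
Second, suppose that for some $m_1,m_2>0$ and all finitely supported $j$ and $w$
\begin{align}\label{eq:trial}
 \Var_\mu\la j,\nabla\p\ra\geq2\la j,\nabla w\ra-m_1\|\nabla_1w\|^2-m_2\|\nabla_2w\|^2 .
\end{align}
The choice $j=\nabla v_{e_i,T}^R$ and $w=v_{e_i,T}^R/m_i$, together with \eqref{eq:packet}, then gives
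$\sigma_-(e_i)\geq1/m_i$.

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $a_0=\delta(\kappa_0)/2$ and $a\leq a_0$. Fix an integer $K\geq\max(K_0(a),2\kappa_0^2)$, and let
$\lambda\geq\lambda_0(K)$ as in Proposition \ref{pr:one}. Let $\eps\leq a/2$, and set $b=a-\eps$ and
$g(s)=1+\eps/(2-\cos(2\pi s))$. In this proof $C$ denotes absolute constants.

Step 1: Properties of $V$. Differentiating \eqref{eq:V} gives
\begin{align}\label{eq:Vbounds}
 |V'(s)-as|\leq C\Big(\eps+\frac\lambda\ell\Big)|s|,\qquad
 |V''(s)-a|\leq C\eps+C\lambda\,\frac{1+s^2}{\ell^2}.
\end{align}
The first bound and the periodicity of $V''$ imply part 1 for small $\eps$ and large $\ell$. Since $\ell$ is
even, the potentials \eqref{eq:shift} satisfy
\begin{align}
 e^{-V_1(s)}=e^{-bs^2/2}e^{\lambda\cos(2\pi s)}\rho_-(s),\qquad e^{-V_2(s)}=e^{-bs^2/2}\rho_+(s),
\end{align}
where
\begin{align}
 \rho_\pm(s)=e^{-\eps s^2/2}\,g(s)\exp\big(\pm\lambda\sin^2(\pi s/\ell)\cos(2\pi s)\big).
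\end{align}
The last factor is entire. It is bounded uniformly in $\ell$ on every horizontal strip and tends to one as
$\ell\to\infty$. By Lemma \ref{le:positive}, $\rho_\pm$ is positive definite for large $\ell$. Thus (H) holds,
with $\vartheta_1$ and $\vartheta_2$ as in Proposition \ref{pr:one}. Proposition \ref{pr:basic} gives the
existence statement and the upper bound in part 2. From now on $\mu\in\G(0)$ for $(V_1,V_2)$.

Step 2: A lower bound in all directions. The functions $g$ and $\cos(2\pi s)$ have period one, so for all $s$
and large $\ell$
\begin{align}
 |V_i(s+1)-2V_i(s)+V_i(s-1)|\leq a+C\lambda/\ell^2\leq\delta(\kappa_0).
\end{align}
Take a large square. Condition on $\p$ outside its interior and on $\p$ modulo one inside. Then
$\p=\p_0+h$, where $\p_0$ is fixed and $h$ is integer valued with zero boundary values. The edge $(x,i)$ carries
the weight $n\mapsto e^{-V_i(\nabla_i\p_0(x)+n)}$, which is a $\kappa_0$-mixture by Lemma \ref{le:mixture}.
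By \eqref{eq:FS0}, the bound \eqref{eq:trial} holds with $m_1=m_2=2\kappa_0$. This completes the proof of
part 2 and shows that
\begin{align}\label{eq:e1}
 \sigma_-(e_1)\geq\frac1{2\kappa_0}.
\end{align}

Step 3: A sharp lower bound in the vertical direction. For finitely supported $w$ let
$J=\sum_{x,i}V_i'(\nabla_i\p(x))\nabla_iw(x)$. Integration by parts in the conditional measure of a large box gives
\begin{align}
 \E_\mu\big(\la j,\nabla\p\ra J\big)=\la j,\nabla w\ra,\qquad
 \E_\mu J^2=\sum_i\E_\mu V_i''(\nabla_i\p(0))\,\|\nabla_iw\|^2 .
\end{align}
Expanding $\E_\mu(\la j,\nabla\p\ra-J)^2\geq0$ shows that \eqref{eq:trial} holds whenever
$m_i\geq\E_\mu V_i''(\nabla_i\p(0))$. By \eqref{eq:moments} we have $\E_\mu\nabla_2\p(0)^2\leq2/a$. With
\eqref{eq:Vbounds} this yields
\begin{align}
 \E_\mu V_2''(\nabla_2\p(0))\leq b+C\eps+C\lambda\,\frac{1+2/a}{\ell^2}\leq b+\frac1{\kappa_0K},
\end{align}
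provided $\eps\leq\eps_0(a)$ and $\ell$ is large. Hence
\begin{align}\label{eq:e2}
 \sigma_-(e_2)\geq\Big(b+\frac1{\kappa_0K}\Big)^{-1}.
\end{align}

Conclusion: Suppose that $\mu$ has a free field limit point with matrix $q$. By \eqref{eq:sandwich},
\eqref{eq:e1}, and \eqref{eq:e2}, we have $q_{11}\leq2\kappa_0$ and $q_{22}\leq b+1/(\kappa_0K)$. Let
$k^\pm=(\pm K^{-1},1)$. Since $K\geq2\kappa_0^2$,
\begin{align}
 \frac12\sum_\pm k^\pm\cdot qk^\pm=q_{22}+\frac{q_{11}}{K^2}\leq b+\frac2{\kappa_0K}.
\end{align}
We use \eqref{eq:sandwich} again, with $|k^\pm|\geq1$ and $1/x\geq1/b-(x-b)/b^2$, and obtain
\begin{align}
 \frac12\sum_\pm\sigma_+(k^\pm)\geq\frac12\sum_\pm\frac1{k^\pm\cdot qk^\pm}\geq\frac1b-\frac2{\kappa_0Kb^2}.
\end{align}
This contradicts Proposition \ref{pr:one}, because $\pi^2/2>2$.
\end{proof}

The potentials \eqref{eq:dipole} satisfy (H) with $b=a$ and $\rho_i=1$. Their second differences with step one
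equal $a$, and $V_2''=a$. So the argument above applies to them unchanged, as claimed in Remark \ref{rem:main}.

\begin{proof}[Proof of Theorem \ref{th:large}]
Step 1: The potential. Let $M'=160M$. Choose $\kappa\leq\min(1,\kappa(1/M'))$ such that
$\Delta=\kappa/(\pi\sqrt{8M'})$ is rational. Set $a=\kappa/M'$, $b=a/2$, $\omega_1=1+\Delta$, and $\omega_2=1$.
By Poisson summation,
\begin{align}\label{eq:theta}
 \theta(s):=\sum_{m\in\Z}e^{-am^2/2}e^{2\pi\ii ms}=\mathrm{const}\cdot\sum_{n\in\Z}e^{-\beta(s-n)^2/2},
 \qquad\beta=\frac{4\pi^2}{a}.
\end{align}
The parameters satisfy
\begin{align}\label{eq:param}
 \gamma=\frac{\pi^2\Delta^2}{b}=\frac\kappa4,\qquad\beta\Delta^2=\frac\kappa2 .
\end{align}
Choose $y>0$ so small that neither function $\theta(\omega_is)$ has a zero in $|\operatorname{Im}s|\leq2y$. Let
$g(s)=1+\eps/(\cosh(2\pi y)-\cos(2\pi s))$, with $\eps>0$ so small that $|(\log g)''|\leq\delta(a)/2$. Let $\ell$
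be a large even multiple of the denominator of $\Delta$. We define $u=(\ell/2,0)$ and
\begin{align}
 e^{-V(s)}=e^{-as^2/2}\,g(s)\Big(e^{-\ell\cos(2\pi s/\ell)}\,\theta(\omega_1s)
 +e^{\ell\cos(2\pi s/\ell)}\,\theta(\omega_2s)\Big).
\end{align}
A shift by $\ell/2$ exchanges the two exponential factors. Writing $i'=3-i$, the potentials \eqref{eq:shift}
therefore satisfy
\begin{align}\label{eq:types}
 e^{-V_i(s)}=e^{-as^2/2}\,g(s)\Big(e^{\ell\cos(2\pi s/\ell)}\,\theta(\omega_is)
 +e^{-\ell\cos(2\pi s/\ell)}\,\theta(\omega_{i'}s)\Big).
\end{align}

Step 2: The upper bound. The factorisation \eqref{eq:H} holds with $\vartheta_i(s)=\theta(\omega_is)$ and
\begin{align}
 \rho_i(s)=e^{\ell}e^{-as^2/4}g(s)\Big(e^{\ell(\cos(2\pi s/\ell)-1)}
 +e^{-\ell(\cos(2\pi s/\ell)+1)}\,\frac{\theta(\omega_{i'}s)}{\theta(\omega_is)}\Big).
\end{align}
On the strip $|\operatorname{Im}s|\leq2y$ we have $|\operatorname{Re}\cos(2\pi s/\ell)|\leq1+O(\ell^{-2})$.
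So the bracket is bounded there uniformly in $\ell$, and it tends to one pointwise. By Lemma \ref{le:positive},
(H) holds for large $\ell$. In particular $\G(0)\neq\emptyset$ for $(V_1,V_2)$; let $\mu$ be any element.
By \eqref{eq:param}, Proposition \ref{pr:two} applies with $\kappa_1=a$ and error $1/M'$. It gives
\begin{align}\label{eq:diag}
 \sigma_+(1,\pm1)\leq\frac2a\Big(\frac1{M'}+\frac4{M'}\Big)=\frac1{16aM}.
\end{align}

Step 3: The lower bound. Given $\p$, assign to the edges independent types $\tau(e)\in\{1,2\}$. The probability of
type $\tau$ is proportional to the summand in \eqref{eq:types} which contains $\theta(\omega_\tau s)$, evaluated at
$s=\nabla\p(e)$. Consider an edge $e$ in direction $i$. If $|\nabla\p(e)|\leq\ell/8$, the conditional probability of
$\tau(e)\neq i$ is at most $e^{-\ell}\max\theta/\min\theta$. By \eqref{eq:moments}, the event
$|\nabla\p(e)|>\ell/8$ has probability at most $64/(b\ell^2)$. So for large $\ell$
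\begin{align}\label{eq:wrong}
 \mathbb P(\tau(e)\neq i)\leq2/M' .
\end{align}

Fix $i$ and a large square. Condition on all types, on $\p$ outside the interior of the square, and on $\p$ modulo
$1/\omega_i$ inside. Then $\p=\p_0+h/\omega_i$, where $h$ is integer valued with zero boundary values. As a function
of $n=\nabla h(e)$, the weight of an edge $e$ in either direction is a product of three factors.
\begin{itemize}
\item The factor $e^{-as^2/2}$ is an $a$-mixture, because $\omega_i\geq1$.
\item The factor $g(s)e^{\pm\ell\cos(2\pi s/\ell)}$ is an $a$-mixture for large $\ell$, by Lemma \ref{le:mixture}.
\item The factor $\theta(\omega_{\tau(e)}s)$ is constant if $\tau(e)=i$. Otherwise it has the form
$\theta(x+n\Delta')$ with $|\Delta'|\leq\Delta$, and this is a $\kappa/2$-mixture by \eqref{eq:theta} and
\eqref{eq:param}.
\end{itemize}
Hence the conditional law of $h$ is a $Q$-mixture with
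\begin{align}
 Q(h)=\sum_e\Big(2a+\frac\kappa2\,\mathbf 1_{\tau(e)\neq i}\Big)\nabla h(e)^2\leq\kappa\|\nabla h\|^2 .
\end{align}
We apply Proposition \ref{pr:FS} with error $1/M'$, recall that $\kappa/M'=a$, and take the expectation. This gives
\begin{align}
 \omega_i^2\Var_\mu\la j,\nabla\p\ra\geq2\la j,\nabla w\ra
 -\sum_e\Big(3a+\frac\kappa2\,\mathbb P(\tau(e)\neq i)\Big)\nabla w(e)^2 .
\end{align}
By \eqref{eq:wrong} the coefficient of the edges in direction $i$ is at most $4a$. Since $\omega_i\leq2$, rescaling
$w$ gives \eqref{eq:trial} with $m_i=16a$ and some finite $m_{i'}$. Thus $\sigma_-(e_i)\geq1/(16a)$.

Together with \eqref{eq:diag} this proves the stated bounds with $\sigma_0=1/(16a)$. A free field limit point would
contradict \eqref{eq:sandwich} and \eqref{eq:trace}.
\end{proof}

\appendix
\section{Two Elementary Lemmas}
\begin{lemma}\label{le:flat}
Let either $p(n)=I_n(\lambda)$, or let $p$ be the $K$-fold convolution on $\Z$ of $e^{-C_0n^2/2}$ for a fixed
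$C_0>0$. Then
\begin{align}
 \sup_{n\in\Z}|\log p(n+1)-2\log p(n)+\log p(n-1)|\to0
\end{align}
as $\lambda\to\infty$ or $K\to\infty$, respectively.
\end{lemma}
\begin{proof}
Fix $n$. Choose $t$ such that the probability distribution $p_t(m)\propto p(m)e^{tm}$ has mean $n$. The second
differences of $\log p_t$ and $\log p$ agree. Let $s^2$ be the variance of $p_t$, and let $\Phi$ be the
characteristic function of $m-n$. We claim that, uniformly in $n$,
\begin{align}
 s\to\infty,\qquad|\Phi(x)|\leq e^{-cs^2x^2}\ \text{ on }[-\pi,\pi],\qquad
 \Phi(x/s)\to e^{-x^2/2}\ \text{ locally uniformly.}
\end{align}
In the first case $n=\lambda\sinh t$ and $s^2=\lambda\cosh t\geq\max(\lambda,|n|)$. The claim then follows from
\begin{align}
 \log\Phi(x)=s^2(\cos x-1)+\ii n(\sin x-x).
\end{align}
In the second case $p_t$ is the $K$-fold convolution of a law proportional to $e^{-C_0(m-t/C_0)^2/2}$. Up to integer
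translations these laws form a compact family with full support and uniform Gaussian tails, and the claim follows
by Taylor expansion. Fourier inversion and dominated convergence now give $s\,p_t(n+n')\to(2\pi)^{-1/2}$ for
$n'\in\{-1,0,1\}$, uniformly in $n$.
\end{proof}

\begin{lemma}\label{le:positive}
Let $\delta,\eps,y>0$ and $g(s)=1+\eps/(\cosh(2\pi y)-\cos(2\pi s))$. Let $R_\ell$ be holomorphic functions near the
strip $|\operatorname{Im}s|\leq2y$ which are even and real on $\R$. Assume that on the strip they are uniformly
bounded and tend to one pointwise as $\ell\to\infty$. Then $e^{-\delta s^2/2}g(s)R_\ell(s)$ is positive definite for
large $\ell$.
\end{lemma}
\begin{proof}
Let $G(s)=e^{-\delta s^2/4}$ and write
\begin{align}
 G^2gR_\ell=G^2g+(Gg)\cdot G(R_\ell-1).
\end{align}
The $n$-th Fourier coefficient of $g$ lies between two positive multiples of $e^{-2\pi y|n|}$. Hence the Fourier
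transforms of $Gg$ and $G^2g$ both lie between two positive multiples of $e^{-y|k|}$. By a shift of the contour to
$\operatorname{Im}s=\pm2y$ and dominated convergence, the Fourier transform of $G(R_\ell-1)$ is bounded by
$o(1)e^{-2y|k|}$. The Fourier transform of the second summand is a convolution, so it is real and bounded by
$o(1)e^{-y|k|}$. For large $\ell$ the Fourier transform of the sum is therefore positive and integrable.
\end{proof}

\end{document}
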